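# An area law for the Anderson model without localisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article concerns the ground state entanglement entropy of free fermions in a random potential on $\mathbb Z^d$. For almost every Fermi energy, the expected entropy of any finite region is shown to be bounded by a constant times the size of its boundary. This holds in every dimension and at every disorder strength, and no localisation is assumed. The proof combines local subspaces, obtained by interpolating a boundary response in the energy, with a new transport estimate. The latter excludes ballistic motion in the Anderson model, with a power gain if the single-site density is smooth.

## 1. Introduction

Let $d\ge1$, and let $V(x)$, $x\in\mathbb Z^d$, be independent random variables with a common density $\rho$. The Anderson Hamiltonian on $\ell^2(\mathbb Z^d)$ is
$$H=T+V,\qquad (Tu)(x)=\sum_{|y-x|_1=1}u(y).$$
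The ground state of non-interacting fermions at Fermi energy $E$ is described by the projection $P_E=1_{(-\infty,E)}(H)$. Its entanglement entropy of order $\alpha>0$ in a finite set $U\subset\mathbb Z^d$ is
$$S_\alpha(E,U)=\operatorname{tr}h_\alpha(1_UP_E1_U),\qquad h_\alpha(t)=\frac{\log(t^\alpha+(1-t)^\alpha)}{1-\alpha}.$$
The limit $\alpha=1$ is the von Neumann entropy. Let $|\partial U|$ be the number of edges leaving $U$. Our aim is to prove the *area law*
$$\mathbb E\,S_\alpha(E,U)\le C\,|\partial U|\tag{1.1}$$
without any knowledge of the spectral type of $H$.

Two regimes are well understood. Without disorder, (1.1) fails: the entropy of a cube of side $L$ grows like $L^{d-1}\log L$ [9, 15, 24]. If $E$ lies in a region of Anderson localisation, (1.1) holds by the work of Pastur and Slavin [19] and of Elgart, Pastur and Shcherbina [7]. Disorder alone is no guarantee, since the logarithm returns at the critical energies of the random dimer model [18]. For the metallic phase of the Anderson model, expected for $d\ge3$ and weak disorder, the area law was predicted on heuristic and numerical grounds by Potter [20] and by Pouranvari, Zhang and Yang [21]. To our knowledge, it has not been proved at any energy outside the localised regime.

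The obstacle is a second open problem. The mean square displacement of a wave packet is at most $Ct^2$ for every potential, and it is conjectured to grow like $t$ in the metallic phase [23, Problem 3]. Diffusion has been established up to times that depend on the disorder strength [5, 8]. As $t\to\infty$, the bound $o(t^2)$ is known for pure point spectrum [22], whereas the motion on trees can be ballistic [2]. We know of no improvement on $t^2$ that is valid throughout the spectrum on $\mathbb Z^d$.

We prove (1.1), together with a matching lower bound, for almost every $E$ in the spectrum (Theorem 6.3). We also prove that the mean square displacement is always $o(t^2)$. Away from the band edges it is $O(t^2\log^{-m}t)$ for every $m$, and $O(t^{2-\delta})$ if $\rho\in C^2$ (Theorem 6.2). The first two statements cover the uniform distribution on any interval.

Our starting point is the condensed pole interpolation method of Hannukainen, Malinen and Ojalammi [10]. They approximate the restrictions to a subdomain of all eigenfunctions in a spectral interval from one small space. The restriction is expressed in terms of boundary values by an operator-valued function of the energy. The modes causing poles near the interval are split off, and the remainder is interpolated at Chebyshev nodes. Here the Fermi projection does the splitting. The proof has three steps.

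1. Interpolation shows that each dyadic energy interval below $E$ contributes only $O(|\partial U|)$ significant singular values to the entanglement. Their size is governed by the mean square displacement.
2. Ballistic transport would force a certain vector to be almost real. Changing the potential at one site rotates the phase of that vector, which gives an inequality.
3. Averaging over a larger box turns this into a differential inequality in the energy resolution. The resulting decay makes the dyadic contributions summable.

Section 2 collects preliminaries. Sections 3 and 4 carry out the first two steps, and Sections 5 and 6 the third.

## 2. Background

**Assumptions 2.1.** The density $\rho$ is bounded, lower semicontinuous and compactly supported.

These are in force throughout. The set
$$\mathcal O:=\{\rho>0\}+(-2d,2d)$$
is a finite union of open intervals, and its closure is the almost sure spectrum of $H$ [3].

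Inner products are antilinear in the first argument, and $u^Tv=\sum_x u(x)v(x)$. Imaginary parts of vectors are taken componentwise. The Schatten quasi-norms are denoted by $\|\cdot\|_p$. We write $X$ for multiplication by $x_1$, and put $K:=[H,X]$. This operator is real and antisymmetric, and $\|K\|\le2$. For $z=E+i\eta$ with $\eta>0$, let
$$G:=(H-z)^{-1},\qquad \psi:=G\delta_0 .$$
Resolvent kernels decay exponentially [3], so $X$ may be applied to all vectors below. Constants $c,C>0$ may depend on $d$, $\rho$, and the energy range and exponents in question. They never depend on $\eta$, $U$ or the realisation of $V$.

### 2.1. The current correlation measure

A bounded random operator is *covariant* if shifting $V$ conjugates it by the same shift. On such operators, $\tau(A)=\mathbb E\langle\delta_0,A\delta_0\rangle$ is a faithful trace. Left and right multiplication by $H$ are commuting bounded self-adjoint maps for the Hilbert norm $\tau(A^*A)^{1/2}$. Let $\sigma(ds,ds')$ be their joint spectral measure at the vector $K$; cf. [13]. It is finite, and it is symmetric because $K^*=-K$.

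If $A$ results from applying a function $\Phi(s,s')$ of the two maps to $K$, we say that $A$ has *multiplier* $\Phi$. Then
$$\mathbb E\|A\delta_0\|^2=\int|\Phi|^2\,d\sigma .$$
For example, $f_1(H)Kf_2(H)$ has multiplier $f_1(s)f_2(s')$, and commutation with $H$ multiplies by $\nu:=s-s'$. For $f\in C^1(\mathbb R)$,
$$\mathbb E\|Xf(H)\delta_0\|^2=\int\Big|\frac{f(s)-f(s')}{s-s'}\Big|^2d\sigma .\tag{2.1}$$
For polynomials this follows from $Xf(H)\delta_0=[X,f(H)]\delta_0$, and the general case follows by approximation. We shall compare
$$F(z):=\mathbb E\|X\psi\|^2=\int\frac{d\sigma}{|s-z|^2|s'-z|^2}\quad\text{and}\quad D(z):=\int\frac{\nu^2}{(\eta^2+\nu^2)^2}\,\frac{d\sigma}{|s-z|^2}.$$
Ballistic motion corresponds to mass of $\sigma$ on the diagonal $\nu=0$. Such mass contributes to $F$ but not to $D$.

### 2.2. Dependence on a single site

Let $\lambda:=V(0)$, and let $\mathbb E_0$ denote the expectation over $\lambda$ alone. Let $G^0$ be the resolvent at $z$ of $H$ restricted to $\mathbb Z^d\setminus\{0\}$, extended by zero. Put
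$$\phi:=\delta_0-G^0T\delta_0,\qquad \Sigma:=z+(T\delta_0)^TG^0T\delta_0,\qquad \Gamma:=\operatorname{Im}\Sigma=\eta\|\phi\|^2 .$$
These do not depend on $\lambda$. Block inversion gives
$$G=G^0+g\,\phi\phi^T,\qquad \psi=g\phi,\qquad g:=(\lambda-\Sigma)^{-1}.\tag{2.2}$$
Since $(H-z)\phi=g^{-1}\delta_0$, we have $(H-z)X\phi=K\phi$. As $X\phi$ vanishes at the origin, $X\phi=G^0K\phi$. Hence
$$N:=\|X\phi\|^2=\|(G^0)^*K\phi\|^2\le4\Gamma\eta^{-3}.\tag{2.3}$$
Further, $\Theta:=\mathbb E_0\operatorname{Im}g=\Gamma\,\mathbb E_0|g|^2$ is at most $\pi\|\rho\|_\infty$. This gives Wegner's estimate $\tau(1_J(H))\le\|\rho\|_\infty|J|$ for Borel sets $J$, as well as
$$\mathbb E\|\psi\|^2\le C\eta^{-1},\qquad \mathbb E_0\|X\psi\|^2=N\Theta/\Gamma\le C\eta^{-3}.\tag{2.4}$$

## 3. Local subspace

Fix $E$ and a nonempty finite set $U$, and write $P=P_E$. In this section $p:=\min(\alpha,1)$, so that
$$c\,t(1-t)\le h_\alpha(t)\le C\,(t(1-t))^{p/2}\quad\text{for }0\le t\le1 .$$
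The nonzero eigenvalues of $1_UP1_U$ and $P1_UP$ coincide. Therefore
$$S_\alpha(E,U)\le C\,\|(1-P)1_UP\|_p^p .\tag{3.1}$$

### 3.1. Representation formula and interpolation

Let $H_+\ge E$ be the restriction of $H$ to the range of $1-P$, and define
$$Z(t):=(H_+-t)^{-1}(1-P)[H,1_U],\qquad t<E .$$
If $Hu=tu$, then $(1-P)1_Uu=Z(t)u$. The right side only involves values of $u$ next to the boundary of $U$, and $\operatorname{rank}Z(t)\le b:=2|\partial U|$. The factor $1-P$ has removed all poles below $E$. Following [10], we build a subspace from the values of $Z$ at Chebyshev nodes. The error estimate is of the kind used by Beckermann and Townsend [4].

**Lemma 3.1.** *Let $J=[E-2\eta,E-\eta)$ and $Y=(1-P)1_U1_J(H)$. Let $t_1,\dots,t_n$ be the Chebyshev nodes of $J$, and let $\Pi_n$ be the orthogonal projection onto $\sum_i\operatorname{range}Z(t_i)$. Then*
$$\|(1-\Pi_n)Y\|_2\le2\cdot4^{-n}\|Y\|_2 .$$
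*Consequently, $\|Y\|_p^p\le C\,b^{1-p/2}\|Y\|_2^p$.*

*Proof.* Commuting $H$ past $1_U$ shows that, for $t<E$,
$$Y=Z(t)1_J(H)+(H_+-t)^{-1}Y(H-t).$$
Iterate this with $t=t_1,\dots,t_n$. With $\omega_i(t)=\prod_{k\le i}(t-t_k)$, the result is
$$Y=\sum_{i=1}^n\omega_i(H_+)^{-1}(1-P)[H,1_U]1_J(H)\,\omega_{i-1}(H)+\omega_n(H_+)^{-1}Y\omega_n(H).$$
By partial fractions, the sum maps into the range of $\Pi_n$. We have $|\omega_n|\le2(\eta/4)^n$ on $J$ and $|\omega_n|\ge\eta^n$ on $[E,\infty)$. This proves the first claim.

As $\operatorname{rank}\Pi_n\le nb$, the singular values of $Y$ satisfy $\sum_{k>nb}s_k^2\le4\cdot16^{-n}\|Y\|_2^2$ for all $n\ge0$. Apply Hölder's inequality to each block $nb<k\le(n+1)b$, and sum over $n$. ∎

### 3.2. Entropy estimate

**Lemma 3.2.** *With $Y$ as above and $z=E+i\eta$,*
$$\mathbb E\|Y\|_2^2\le C\,|\partial U|\,\big(\eta^3F(z)\big)^{1/2}.$$

*Proof.* For $s\ge E$ and $s'\in J$ we have $|s-s'|\ge|s-z|$ and $|s'-z|^2\le5\eta^2$. Thus $|(s-z)^{-1}-(s'-z)^{-1}|^2\ge1/(5\eta^2)$. The spectral theorem for Hilbert–Schmidt operators gives $\|Y\|_2^2\le5\eta^2\|[G,1_U]\|_2^2$.

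Next, $|U\setminus(U+x)|\le|x|_1|\partial U|$ for $x\in\mathbb Z^d$. By stationarity and the symmetry of the coordinates,
$$\mathbb E\|[G,1_U]\|_2^2\le2|\partial U|\sum_x|x|_1\,\mathbb E|\psi(x)|^2\le2d\,|\partial U|\,\big(\mathbb E\|\psi\|^2\big)^{1/2}F(z)^{1/2}.$$
Now use (2.4). ∎

**Theorem 3.3.** *Uniformly for $E$ in a bounded set and for all finite $U$,*
$$\mathbb E\,S_\alpha(E,U)\le C\,|\partial U|\Big(1+\sum_{j\ge0}\big(8^{-j}F(E+i2^{-j})\big)^{p/4}\Big).$$

*Proof.* The intervals $J$ with $\eta=2^{-j}$, $j\in\mathbb Z$, partition $(-\infty,E)$. The corresponding operators $Y_j$ sum to $(1-P)1_UP$, with norm convergence since $1_U$ has finite rank. The function $\|\cdot\|_p^p$ is subadditive for $p\le1$ [17]. Combine (3.1) with Lemmas 3.1 and 3.2 and Jensen's inequality. Only boundedly many $Y_j$ with $j<0$ are nonzero, and (2.4) bounds their contribution by $C|\partial U|$. ∎

By (2.4), each term of the series is bounded. It remains to prove that the terms decay.

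## 4. Single-site estimate

Consider the vector $\xi:=G^*K\psi$. If $K$ commuted with $H$, then $\xi$ would be real and would vanish at the origin. The next lemma shows that $D$ controls the failure of both properties. Its proof splits the current with a resolvent corrector, as Kipnis and Varadhan do for Markov processes [12].

**Lemma 4.1.** *We have $\mathbb E\|\operatorname{Im}\xi\|^2\le16D(z)$ and $\mathbb E\big[|\xi(0)|^2\|\phi\|^2\big]\le25D(z)$.*

*Proof.* Since $H$ and $K$ are real, $\operatorname{Im}\xi=\frac1{2i}(G^*KG-GKG^*)\delta_0$. The multiplier of this operator is $\eta\nu\,|s-z|^{-2}|s'-z|^{-2}$. As $\eta^2+\nu^2\le2|s-z|^2+2|s'-z|^2$, its modulus is at most
$$\frac{2|\nu|}{\eta^2+\nu^2}\Big(\frac1{|s-z|}+\frac1{|s'-z|}\Big).$$
The first claim follows from the symmetry of $\sigma$.

For the second claim, define
$$B:=\frac\eta2\int_{\mathbb R}e^{-\eta|t|}e^{itH}Ke^{-itH}\,dt,\qquad A:=\eta^{-2}[H,B].$$
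Their multipliers are $\eta^2/(\eta^2+\nu^2)$ and $\nu/(\eta^2+\nu^2)$, so $K=B+[H,A]$. Both operators are real, $B$ is antisymmetric, and $A$ is symmetric. We estimate the two corresponding parts of $\xi(0)=\langle\psi,K\psi\rangle$.

Using $H\psi=z\psi+\delta_0$ and $G-G^*=2i\eta G^*G$, we get
$$\langle\psi,[H,A]\psi\rangle=-2i\eta\langle\psi,A\psi\rangle+2i\eta\langle GA\delta_0,\psi\rangle .$$
The vector $\zeta:=G^*G\delta_0$ is real, $\eta\|\zeta\|\le\|\psi\|$, and $\psi=(H-E)\zeta+i\eta\zeta$. By the antisymmetry of $B$,
$$\langle\psi,B\psi\rangle=2i\eta\,\zeta^THB\zeta=i\eta\,\zeta^T[H,B]\zeta=i\eta^3\zeta^TA\zeta .$$
Therefore
$$|\xi(0)|\le\eta\|\psi\|\,\big(2\|A\psi\|+2\|GA\delta_0\|+\eta\|A\zeta\|\big).$$
Each of $\|A\psi\|$, $\|GA\delta_0\|$ and $\eta\|A\zeta\|$ has second moment at most $D(z)$, as their multipliers show. Finally, $\eta\|\psi\|\|\phi\|=|g|\Gamma\le1$. ∎

For a measurable function $0\le\varrho\le\rho$, define
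$$\gamma_\varrho:=\int|g|^2\varrho\,d\lambda-\Big|\int g^2\varrho\,d\lambda\Big|\ \ge0 .$$
This measures how much the phase of $g$ varies with $\lambda$. The next result expresses a principle familiar from Kotani theory in one dimension [14]: perfect transmission is incompatible with the freedom to change the potential locally.

**Proposition 4.2.** *We have $\mathbb E[N\gamma_\varrho]\le162D(z)$ and $\mathbb E[N\Theta^4]\le CD(z)$.*

*Proof.* By (2.2),
$$\xi=g\,a+\xi(0)\bar\phi,\qquad a:=(G^0)^*K\phi .$$
The vector $a$ does not depend on $\lambda$, and $\|a\|^2=N$ by (2.3). Lemma 4.1 gives $\mathbb E\|\operatorname{Im}(ga)\|^2\le81D(z)$. On the other hand,
$$2\|\operatorname{Im}(ga)\|^2=|g|^2N-\operatorname{Re}(g^2a^Ta),\qquad|a^Ta|\le N .$$
Integrating against $\varrho\le\rho$ proves the first claim.

For the second claim, it suffices to show that $\gamma_\rho\ge c\Theta^4$. Let $\vartheta=\arg g\in(0,\pi)$, so that $|d\vartheta/d\lambda|=\Gamma|g|^2$. For a suitable constant $\vartheta_0$,
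$$\Theta=\int_0^\pi\rho\,d\vartheta,\qquad\Gamma\gamma_\rho=2\int_0^\pi\sin^2(\vartheta+\vartheta_0)\,\rho\,d\vartheta .$$
The set where $|\sin(\vartheta+\vartheta_0)|\le\varepsilon$ has length at most $\pi\varepsilon$. The choice $\varepsilon=\Theta/(2\pi\|\rho\|_\infty)$ gives $\Gamma\gamma_\rho\ge\Theta\varepsilon^2$. It remains to note that $\Theta\le1/\Gamma$. ∎

## 5. Extended subdomain

We want to replace $\gamma_\rho$ in Proposition 4.2 by $\mathbb E_0|g|^2$, since $F=\mathbb E[N\,\mathbb E_0|g|^2]$. This cannot be done pointwise, because the phase of $g$ may be almost constant. We therefore extend the site $0$ to a box $Q=\{|x|_\infty\le L\}$. Let $\mathbb E_Q$ and $\mathbb P_Q$ denote averaging over $V|_Q$ with the remaining potential fixed. Throughout this section $0<\eta\le1$, and
$$F_*:=F(z)+\eta^{-1}.$$

### 5.1. Local density of states

The following is a conditional version of the positivity of the density of states; cf. [11].

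**Lemma 5.1.** *Each $E_0\in\mathcal O$ has a neighbourhood $I$ and a box $Q$ such that $\mathbb P_Q(\Theta\ge c)\ge c$ for all $E\in I$ and all values of $V$ outside $Q$.*

*Proof.* Choose $v_0$, $\varepsilon_0>0$ and a compact neighbourhood $I$ of $E_0$ such that $I-v_0\subset(-2d,2d)$ and $\rho\ge c_0>0$ on $[v_0-2\varepsilon_0,v_0+2\varepsilon_0]$. For $0<\beta\le1$, put
$$f:=(T+v_0-z-i\beta)^{-1}\delta_0 .$$
The spectral measure of $T$ at $\delta_0$ is a $d$-fold convolution of the arcsine law. Its density is bounded below on compact subsets of $(-2d,2d)$. Hence $\operatorname{Im}f(0)\ge3c_1>0$, uniformly in $E\in I$, $\eta$ and $\beta$.

Take $V=v_0+v+t$ on $Q$, where $\|v\|_\infty\le\varepsilon_1\le\varepsilon_0$ and $t$ is a scalar. Then $1_QG1_Q=(\mathsf M+t)^{-1}$ for a matrix $\mathsf M$ with $\operatorname{Im}\mathsf M\le-\eta$. So $g=g(t)$ extends to a bounded analytic function on $\operatorname{Im}t\le0$, with $\operatorname{Im}g\ge0$ and $|g(-i\beta)|\le1/\beta$ for all $\beta>0$. Poisson's formula with $\beta\to\infty$ gives $\int_{\mathbb R}\operatorname{Im}g\,dt\le\pi$. The same formula then gives
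$$\operatorname{Im}g(-i\beta)\le\frac1{\pi\beta}\int_{-\varepsilon_0}^{\varepsilon_0}\operatorname{Im}g\,dt+\frac\beta{\varepsilon_0^2}.\tag{5.1}$$

Truncate $f$ to $|x|_\infty\le L-1$. The truncation solves the resolvent equation for $t=-i\beta$ up to a residual supported in $Q$. Since $\|f\|\le\beta^{-1}$ and $\||x|f\|\le C\beta^{-2}$, the residual has norm at most $\varepsilon_1\beta^{-1}+C\beta^{-2}L^{-1}$. Thus
$$|g(-i\beta)-f(0)|\le\varepsilon_1\beta^{-2}+C\beta^{-3}L^{-1}.$$
Fix $\beta\le\min(1,c_1\varepsilon_0^2)$, and then fix $\varepsilon_1$ and $L$ so that the right side is at most $c_1$. By (5.1),
$$\int_{-\varepsilon_0}^{\varepsilon_0}\operatorname{Im}g\,dt\ge\pi\beta c_1 .$$
Integrating over $v$ and using $\rho\ge c_0$, we obtain $\mathbb E_Q\Theta=\mathbb E_Q\operatorname{Im}g\ge c$. The claim follows because $\Theta\le\pi\|\rho\|_\infty$. ∎

### 5.2. Comparison of weights

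We need the Remez inequality of Brudnyi and Ganzburg [6]. For a nonzero real polynomial $\mathsf p$ of degree at most $n$ on a cube $\mathcal C\subset\mathbb R^k$, it states that
$$\big|\{v\in\mathcal C:\ |\mathsf p(v)|\le\varepsilon\sup\nolimits_{\mathcal C}|\mathsf p|\}\big|\le4k\,\varepsilon^{1/n}|\mathcal C| .\tag{5.2}$$
The next proof resamples the potential, in the spirit of the fractional moment method [1].

**Lemma 5.2.** *Let $I$ and $Q$ be as in Lemma 5.1, and put $\theta:=1/(4|Q|)$ and $\widetilde N:=N/(1+|\Sigma|^2)$. For $E\in I$ and $0<\varepsilon\le1$,*
$$\mathbb E\widetilde N\le C\varepsilon^{-1}D(z)+C\varepsilon^\theta F_* .$$

*Proof.* Fix $V$ outside $Q$, and let $v=V|_{Q\setminus\{0\}}$. Let $\mathsf q(v)\ne0$ be the determinant of the Schur complement of $(G^0)^{-1}$ on $Q\setminus\{0\}$. By block inversion, $\mathsf q\phi$ is a vector-valued polynomial in $v$ of degree at most $|Q|$. Hence $N=\mathsf p_1/\mathsf p_2$, where $\mathsf p_1=\|X\mathsf q\phi\|^2$ and $\mathsf p_2=|\mathsf q|^2$ have degree at most $2|Q|$.

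Put $\overline N:=\sup\mathsf p_1/\sup\mathsf p_2$, with suprema over a fixed cube containing the support of $v$. Since $\rho$ is bounded, (5.2) gives
$$\mathbb P_Q(N<\varepsilon\overline N)+\mathbb P_Q(N>\overline N/\varepsilon)\le C\varepsilon^{2\theta}.\tag{5.3}$$
Together with Lemma 5.1, this yields $\mathbb E_Q[N\Theta^4]\ge c\overline N$. So $\mathbb E\overline N\le CD(z)$ by Proposition 4.2. With $\mathcal A:=\{N>\overline N/\varepsilon\}$, it remains to prove that
$$\mathbb E[\widetilde N1_{\mathcal A}]\le C\varepsilon^\theta F_* .\tag{5.4}$$

Let $Q^+=\{|x|_\infty\le L+1\}$, and define
$$w:=1+\mathbb E_Q\sum_{x\in Q^+}\|XG\delta_x\|^2 .$$
Stationarity and (2.4) give $\mathbb Ew\le CF_*$. Let $G'$ be the resolvent for any potential that agrees with $V$ outside $Q$. Since $(H-z)\phi$ is supported at the origin, $\phi$ is represented outside $Q$ by its values near the boundary:
$$1_{Q^c}\phi=G'[T,1_{Q^c}]\phi .$$
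The vector $[T,1_{Q^c}]\phi$ is supported in $Q^+$. Apply $X$, use the Cauchy–Schwarz inequality, and average over the potential of $G'$ in $Q$. This gives
$$N\le Cw\,\|1_{Q^+}\phi\|^2 .\tag{5.5}$$

By (2.2), $XG\delta_x=XG^0\delta_x+g\,\phi(x)X\phi$, where only $g$ depends on $\lambda$. Moreover,
$$\mathbb E_0|g-\mathbb E_0g|^2=\frac12\iint\frac{|\lambda-\lambda'|^2\rho(\lambda)\rho(\lambda')}{|\lambda-\Sigma|^2|\lambda'-\Sigma|^2}\,d\lambda\,d\lambda'\ge\frac c{(1+|\Sigma|^2)^2}.$$
Hence
$$\mathbb E_0\|XG\delta_x\|^2\ge\frac{c\,N|\phi(x)|^2}{(1+|\Sigma|^2)^2}.$$
Summing over $x\in Q^+$ and using (5.5), we find that $\mathbb E[\widetilde N^2/w]\le CF_*$. As $w$ does not depend on $V|_Q$, (5.3) gives $\mathbb E[w1_{\mathcal A}]\le C\varepsilon^{2\theta}F_*$. The Cauchy–Schwarz inequality now proves (5.4). ∎

### 5.3. The main inequality

**Proposition 5.3.** *Let $I\subset\mathcal O$ be compact, and let $\kappa>0$. For $E\in I$, $0<\eta\le1$ and $R\ge1$,*
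$$F(z)\le CR^\kappa\big(D(z)+\eta^{-1}\big)+CR^{-1}\eta^{-3},\tag{5.6}$$
*with $C$ independent of $R$. If $\rho\in C^2(\mathbb R)$, then*
$$F(z)\le C\big(D(z)+\eta^{-1}\big).\tag{5.7}$$

*Proof.* By compactness, we may assume that $I$ is as in Lemma 5.1. Let $\varrho\in C^2(\mathbb R)$ satisfy $0\le\varrho\le\rho$. Two integrations by parts give
$$\int g^2\varrho\,d\lambda=-\int\varrho''(\lambda)\log(\lambda-\Sigma)\,d\lambda,$$
which is bounded for bounded $\Sigma$. For large $\Sigma$, the left side is $O(|\Sigma|^{-2})$. Hence $\int|g|^2\varrho\,d\lambda\le\gamma_\varrho+C_\varrho(1+|\Sigma|^2)^{-1}$. Proposition 4.2 and Lemma 5.2 yield
$$F_\varrho:=\mathbb E\Big[N\int|g|^2\varrho\,d\lambda\Big]\le C_\varrho\big(\varepsilon^{-1}D(z)+\varepsilon^\theta F_*\big).\tag{5.8}$$
If $\rho\in C^2$, take $\varrho=\rho$, so that $F_\varrho=F$. A small $\varepsilon$ gives (5.7), since $F$ is finite.

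In general, let $0<q<1/(2d)$. Choose a compact set $\mathcal S\subset\{\rho>0\}$ with $\mathbb P(\lambda\notin\mathcal S)\le q$. By lower semicontinuity, $\varrho$ can be chosen positive on $\mathcal S$. We show that sites with potential in $\mathcal S$ control the others, using the cone property of lattice solutions; cf. [16].

Define the stationary field
$$u_x:=1+\|(X-x_1)G\delta_x\|+\|G\delta_x\| .$$
By (2.4) and the choice of $\varrho$,
$$\mathbb E[u_0^2;\ \lambda\in\mathcal S]\le C_q(F_\varrho+\eta^{-1}).$$
The identity $G(H-z)\delta_{x+e_1}=\delta_{x+e_1}$ expresses $G\delta_x$ in terms of $\delta_{x+e_1}$ and the vectors $G\delta_y$, $y\in x+\mathcal N$. Here $\mathcal N$ consists of the $2d$ steps $e_1$, $2e_1$ and $e_1\pm e_i$, $i\ge2$. Thus
$$u_x\le C_0\max_{y\in x+\mathcal N}u_y,$$
with $C_0\ge1$ independent of $q$. For each $k\ge1$, there is consequently a path $0,x^1,\dots,x^k$ with steps in $\mathcal N$ along which $u_0\le C_0^{\,j}u_{x^j}$.

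Let $\mathcal B$ be the event that some path from $0$ with $k$ steps in $\mathcal N$ has $V(x^j)\notin\mathcal S$ for all $1\le j\le k$. The first coordinate increases strictly along each path. So $\mathcal B$ is independent of $\lambda$, and $\mathbb P(\mathcal B)\le(2dq)^k$. By (2.4), the event $\mathcal B$ contributes at most $C(2dq)^k\eta^{-3}$ to $F$.

Outside $\mathcal B$, we have $u_0\le C_0^ku_x$ for some $x$ with $V(x)\in\mathcal S$, among at most $(4d)^k$ sites. With $C_1:=4dC_0^2$, stationarity gives
$$F\le C_qC_1^k(F_\varrho+\eta^{-1})+C(2dq)^k\eta^{-3}.$$
Insert (5.8), and choose $\varepsilon^\theta$ to be a small multiple of $C_1^{-k}$ in order to absorb $F$. With $C_2:=C_1^{1+1/\theta}$, we obtain
$$F\le C_qC_2^k\big(D+\eta^{-1}\big)+C(2dq)^k\eta^{-3}.$$
As $C_2$ is independent of $q$, we may fix $q$ such that $C_2\le(2dq)^{-\kappa}$. Taking the least $k\ge1$ with $(2dq)^k\le1/R$ proves (5.6). ∎

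## 6. Transport and the area law

For a Lipschitz function $\varphi\ge0$ with compact support in $\mathcal O$, define
$$M(\eta):=\int\varphi(s)\,\frac{\eta^2}{\eta^2+\nu^2}\,d\sigma .$$

**Proposition 6.1.** *For every $m>0$ and $0<\eta\le1$,*
$$M(\eta)+\eta^3\int\varphi(E)F(E+i\eta)\,dE\le C\,\big(\log(e/\eta)\big)^{-m}.$$
*If $\rho\in C^2(\mathbb R)$, the right side can be replaced by $C\eta^\delta$ for some $\delta>0$.*

*Proof.* We have $|\varphi(E)-\varphi(s)|\le C|E-s|^{1/2}$ and
$$\int\frac{dE}{|s-z|^2|s'-z|^2}=\frac{2\pi}{\eta(4\eta^2+\nu^2)},\qquad\int\frac{\eta\,dE}{|s-z|^2}=\pi .$$
Replacing $\varphi(E)$ by $\varphi(s)$ under the integrals therefore gives
$$\frac\pi2M-C\eta^{1/2}\le\eta^3\!\int\varphi F\,dE\le2\pi M+C\eta^{1/2},\qquad\eta^3\!\int\varphi D\,dE\le\frac\pi2\,\eta M'+C\eta^{1/2}.\tag{6.1}$$
For the last inequality, we used
$$\eta\,\partial_\eta\frac{\eta^2}{\eta^2+\nu^2}=\frac{2\eta^2\nu^2}{(\eta^2+\nu^2)^2}.$$

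Integrate (5.6) against $\eta^3\varphi$. Since $M'\ge0$, we get
$$\delta\,(M-C/R)\le\eta M'+\eta^{1/2},\qquad\text{where }\delta=cR^{-\kappa}\le\tfrac14 .$$
Thus the derivative of $\eta^{-\delta}(M-C/R)$ is at least $-\eta^{-\delta-1/2}$. Integration over $[\eta,1]$ gives
$$M(\eta)\le C/R+(M(1)+4)\,\eta^\delta .$$
This holds for all $R\ge1$. Take $\kappa=1/(2m)$ and $R=(\log(e/\eta))^m$. Then $\eta^\delta\le C\exp(-c\sqrt{\log(e/\eta)})$, which proves the bound for $M$. If $\rho\in C^2$, use (5.7) instead; then $\delta$ is fixed and the term $C/R$ is absent. The bounds for $F$ follow from (6.1). ∎

**Theorem 6.2.** *Under Assumptions 2.1, in every dimension,*
$$\lim_{t\to\infty}t^{-2}\,\mathbb E\big\||x|\,e^{-itH}\delta_0\big\|^2=0 .$$
*For $f\in C_c^\infty(\mathcal O)$, $m>0$ and $t\ge2$,*
$$\mathbb E\big\||x|\,e^{-itH}f(H)\delta_0\big\|^2\le C\,t^2(\log t)^{-m}.$$
*If $\rho\in C^2(\mathbb R)$, the last bound improves to $Ct^{2-\delta}$, where $\delta>0$ depends on $d$, $\rho$ and the support of $f$.*

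*Proof.* By symmetry, we may replace $|x|$ by $X$. The divided difference of $e^{-its}f(s)$ has modulus at most $|f(s)|\min(t,2/|\nu|)+\|f'\|_\infty$. By (2.1),
$$\mathbb E\|Xe^{-itH}f(H)\delta_0\|^2\le C+Ct^2M(1/t),\qquad\text{where }\varphi=|f|^2 .$$
Proposition 6.1 gives both rates.

Without $f$, dominated convergence in (2.1) shows that the limit is $\sigma(\{s=s'\})$. Since $M(\eta)\to0$ for every $\varphi$, the part of the diagonal over $\mathcal O$ has measure zero. The marginal of $\sigma$ is dominated by $4\tau(1_{(\cdot)}(H))$. By Wegner's estimate, it does not charge the finite set $\overline{\mathcal O}\setminus\mathcal O$. ∎

We can now prove the main result.

**Theorem 6.3.** *Under Assumptions 2.1, in every dimension, the following holds for Lebesgue almost every $E\in\mathbb R$. For each $\alpha>0$, there is $C_\alpha(E)<\infty$ such that*
$$\mathbb E\,S_\alpha(E,U)\le C_\alpha(E)\,|\partial U|\qquad\text{for all finite }U\subset\mathbb Z^d .$$
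*The function $C_\alpha$ can be taken locally integrable on $\mathcal O$. Conversely, for every $E\in\mathcal O$ there is $c_\alpha(E)>0$ such that $\mathbb E\,S_\alpha(E,U)\ge c_\alpha(E)|\partial U|$ for all finite $U$.*

*Proof.* Let $I\subset\mathcal O$ be compact, and let $p=\min(\alpha,1)$. Apply Proposition 6.1 with $\varphi\ge1_I$ and $m=8/p$. By Hölder's inequality,
$$\int_I\big(8^{-j}F(E+i2^{-j})\big)^{p/4}\,dE\le C(1+j)^{-2}.$$
So the series in Theorem 3.3 is integrable over $I$, and hence finite almost everywhere in $\mathcal O$. For $E\notin\overline{\mathcal O}$, the series converges because $F(E+i\eta)$ stays bounded. As $h_\alpha$ is non-increasing in $\alpha$, one null set serves for all $\alpha$.

For the lower bound (cf. [7, 19]), write $P=P_E$. Then
$$\mathbb E\,S_\alpha(E,U)\ge c\sum_{x\in U,\ y\notin U}\mathbb E|P(x,y)|^2\ge c\,|\partial U|\;\mathbb E|P(0,e_1)|^2 .$$
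Suppose that the last expectation vanishes. By symmetry, all nearest-neighbour entries of $P$ then vanish almost surely. The diagonal part $P'$ of $P$ therefore satisfies $0\le P'\le1$ and
$$0=\tau\big((H-E)(P'-P)\big)=\tau\big(|H-E|\,[(1-P)P'(1-P)+P(1-P')P]\big).$$
By Wegner's estimate, $E$ is almost surely not an eigenvalue. Hence both non-negative operators in the bracket vanish, and $P'=P$. A diagonal projection commuting with $H$ is $0$ or $1$. This is impossible, as $E$ is an interior point of the spectrum. ∎

**Remark 6.4.** At the exceptional energies, at most one logarithm is lost. In the proof of Theorem 3.3, Wegner's estimate gives $\mathbb E\|Y_j\|_2^2\le C2^{-j}|U|$. Using this for $2^j>|U|$, and (2.4) for the other $j$, yields $\mathbb E\,S_\alpha(E,U)\le C|\partial U|\log(2+|U|)$ for every $E$.

## 7. Conclusions

The area law (1.1) holds for the Anderson model in every dimension and at every disorder strength, for almost every Fermi energy. In particular, the order of growth of the expected entropy cannot distinguish a metallic phase from a localised one. Any amount of independent disorder satisfying Assumptions 2.1 removes the logarithm of the clean Fermi gas.

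The local subspaces of Lemma 3.1 reduce all the entropies to the single quantity $F$. The decay of $\eta^3F$ rests on stationarity, on the reality of $H$, and on the freedom to vary one value of the potential. The same estimate excludes ballistic motion.

Several questions remain. We have not shown that the exceptional set of energies is empty, and distributions with atoms are not covered. For the uniform distribution, we obtain all logarithmic gains in Theorem 6.2 but no power gain. The exponent $\delta$ produced by the proof is small, so the conjectured diffusive bound remains open.

## References

1. M. Aizenman and S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys., 157 (1993).
2. M. Aizenman and S. Warzel, *Absolutely continuous spectrum implies ballistic transport for quantum particles in a random potential on tree graphs*, J. Math. Phys., 53 (2012).
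3. M. Aizenman and S. Warzel, *Random Operators*, American Mathematical Society, 2015.
4. B. Beckermann and A. Townsend, *On the singular values of matrices with displacement structure*, SIAM J. Matrix Anal. Appl., 38 (2017).
5. A. Black, R. Drogin and F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, preprint, 2025.
6. Yu. A. Brudnyi and M. I. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Math. USSR-Izv., 7 (1973).
7. A. Elgart, L. Pastur and M. Shcherbina, *Large block properties of the entanglement entropy of free disordered fermions*, J. Stat. Phys., 166 (2017).
8. L. Erdős, M. Salmhofer and H.-T. Yau, *Quantum diffusion for the Anderson model in the scaling limit*, Ann. Henri Poincaré, 8 (2007).
9. D. Gioev and I. Klich, *Entanglement entropy of fermions in any dimension and the Widom conjecture*, Phys. Rev. Lett., 96 (2006).
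10. A. Hannukainen, J. Malinen and A. Ojalammi, *Distributed solution of Laplacian eigenvalue problems*, arXiv:2006.10427, 2020.
11. P. D. Hislop and P. Müller, *A lower bound for the density of states of the lattice Anderson model*, arXiv:0705.1707, 2007.
12. C. Kipnis and S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys., 104 (1986).
13. A. Klein, O. Lenoble and P. Müller, *On Mott's formula for the ac-conductivity in the Anderson model*, Ann. of Math., 166 (2007).
14. S. Kotani, *Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators*, in Stochastic Analysis, North-Holland, 1984.
15. H. Leschke, A. V. Sobolev and W. Spitzer, *Scaling of Rényi entanglement entropies of the free Fermi-gas ground state: a rigorous proof*, Phys. Rev. Lett., 112 (2014).
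16. L. Li and L. Zhang, *Anderson–Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle*, Duke Math. J., 171 (2022).
17. C. A. McCarthy, *$c_p$*, Israel J. Math., 5 (1967).
18. P. Müller, L. Pastur and R. Schulte, *How much delocalisation is needed for an enhanced area law of the entanglement entropy?*, Comm. Math. Phys., 376 (2020).
19. L. Pastur and V. Slavin, *Area law scaling for the entropy of disordered quasifree fermions*, Phys. Rev. Lett., 113 (2014).
20. A. C. Potter, *Boundary-law scaling of entanglement entropy in diffusive metals*, preprint, 2014.
21. M. Pouranvari, Y. Zhang and K. Yang, *Entanglement area law in disordered free fermion Anderson model in one, two, and three dimensions*, Adv. Condens. Matter Phys. (2015).
22. B. Simon, *Absence of ballistic motion*, Comm. Math. Phys., 134 (1990).
23. B. Simon, *Schrödinger operators in the twenty-first century*, in Mathematical Physics 2000, Imperial College Press, 2000.
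24. M. M. Wolf, *Violation of the entropic area law for fermions*, Phys. Rev. Lett., 96 (2006).
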